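\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\G}{\mathfrak g}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}

\title{Many-body annihilation: the Kang--Redner law in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Random walks of $N\ge2$ types on $\Z^d$, with a common jump rate, disappear through a reaction $k_1A_1+\dots+k_NA_N\to\emptyset$ of order $K\ge3$. The scaling theory of Kang and Redner (1985) predicts that, from a balanced random start, the density decays like $t^{-d/4}$ below dimension $4/(K-1)$ and like $t^{-1/(K-1)}$ above it. We prove this for every initial density and every reaction rate, including instantaneous reaction. We also find the leading constant and the scaling limit of the configuration. At the critical dimension there is no logarithmic correction, and the limit is described by a reaction--diffusion equation with white noise initial data.
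\end{abstract}

\section{Introduction and Main Results}

This paper concerns a system of random walks on $\Z^d$ that models the irreversible reaction
\[ k_1A_1+\dots+k_NA_N\to\emptyset \]
between $N\ge2$ types of particles. The $k_i$ are positive integers, and the \emph{order} $K=\sum_ik_i$ is at least $3$. The smallest examples are $A+B+C\to\emptyset$ and $2A+B\to\emptyset$. Call a set of $K$ particles a \textbf{team} if it contains $k_i$ particles of type $i$ for each $i$. Initially the numbers of particles of each type at each site are independent and Poisson, with mean $k_i\rho_0$ for type $i$. Every particle jumps to each neighboring site at rate $1$. A team whose members all occupy one site is removed at rate $\lambda\in(0,\infty]$, where $\lambda=\infty$ means at once.

How many particles remain at time $t$? Are the types still mixed?

\begin{definition}
Let $\eta_i(x,t)$ be the number of particles of type $i$ at $x$ at time $t$, and put $a_i=\eta_i/k_i$. The \textbf{density} is $\rho(t)=\E a_i(0,t)$. It is nonincreasing and does not depend on $i$.
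\end{definition}

The law of mass action gives the decay $t^{-1/(K-1)}$. However, reactions preserve the differences $a_i-a_j$, whose initial fluctuations only decay like $t^{-d/4}$. Kang and Redner \cite{KR} (see also \cite{KMOR}) argued that the slower of the two mechanisms determines the kinetics of many-body reactions. The predicted exponent is thus
\[ \alpha=\min\Big\{\frac d4,\ \frac1{K-1}\Big\}. \]

We need some notation to describe the limits. Let $p_t$ be the transition kernel of one particle. When $d(K-1)\ge4$, put
\[ G=\int_0^\infty\sum_xp_t(x)^K\,dt,\qquad \chi=\prod_i\frac{k_i^{k_i}}{k_i!},\qquad \kappa=\frac{\chi}{\lambda^{-1}+G},\qquad F(V)=\kappa\prod_i(V_i)_+^{k_i} \]
for $V\in\R^N$. Let $W_1,\dots,W_N$ be independent white noises on $\R^d$, with heat flows
\[ \G_i(x,u)=\sqrt{\rho_0/k_i}\int(4\pi u)^{-d/2}e^{-|x-z|^2/4u}\,W_i(dz). \]
When $d(K-1)=4$, let $U^s$ be the solution on $\R^d\times[s,\infty)$ of
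\begin{equation}\label{limit}
\partial_uU^s=\Delta U^s-F(U^s+\G_1,\dots,U^s+\G_N),\qquad U^s(\cdot,s)=-\min_i\G_i(\cdot,s).
\end{equation}
In Section \ref{s.crit} we construct $U^s$ and show that it increases to a finite limit $U$ as $s\downarrow0$.

Our first result confirms the prediction and gives the constant.

\begin{theorem}\label{main}
For all $d\ge1$, $\rho_0>0$ and $\lambda\in(0,\infty]$, the limit $\cc=\lim_{t\to\infty}t^\alpha\rho(t)$ exists in $(0,\infty)$.
\begin{itemize}
\item[(i)] If $d(K-1)<4$, then $\cc=\sqrt{\rho_0}\,(8\pi)^{-d/4}\,\E\max_i(\xi_i/\sqrt{k_i})$, where the $\xi_i$ are independent standard Gaussians.
\item[(ii)] If $d(K-1)>4$, then $\cc=((K-1)\kappa)^{-1/(K-1)}$.
\item[(iii)] If $d(K-1)=4$, then $\cc=\E U(0,1)$.
\end{itemize}
\end{theorem}

For example, the density for $A+B+C\to\emptyset$ is asymptotic to $\frac32\sqrt{\rho_0/\pi}\,(8\pi t)^{-1/4}$ on $\Z$, to $\E U(0,1)\,t^{-1/2}$ on $\Z^2$, and to $\sqrt{(\lambda^{-1}+G)/2t}$ in higher dimensions.

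The second result describes where the surviving particles are.

\begin{theorem}\label{profile}
As $t\to\infty$, the random measures $t^{\alpha-d/2}\sum_xa_i(x,t)\delta_{x/\sqrt t}$, $1\le i\le N$, converge jointly in law, for the vague topology, to $\varrho_i(x)\,dx$. In the three cases of Theorem \ref{main},
\[ \text{(i) }\ \varrho_i(x)=\G_i(x,1)-\min_j\G_j(x,1),\qquad \text{(ii) }\ \varrho_i(x)=\cc,\qquad \text{(iii) }\ \varrho_i(x)=U(x,1)+\G_i(x,1). \]
\end{theorem}

So below the critical dimension some type is missing at every point of the limit, while above it the types are evenly mixed.

\subsection{Related models: pair reactions and one-type reactions}

For $A+B\to\emptyset$, the decay $t^{-d/4}$ was predicted in \cite{OZ,TW}. Bramson and Lebowitz proved that the density has order $t^{-\min\{d/4,1\}}$ \cite{BL91}, and they found the Gaussian limit for $d<4$ \cite{BL01}. Case (i) above is the many-body form of their result. Lee and Cardy \cite{LC} argued by field theory that for $d>2$ the pair reaction follows a rate equation with random initial data, and \eqref{limit} is an equation of that kind. More recent rigorous work allows one type to be slower or immobile \cite{CRS,JJLS,BP}, and again concerns pair reactions.

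For a single type, van den Berg and Kesten \cite{BK} justified the mean-field equation for coalescing walks in high dimension. Stephenson \cite{St} extended this to reactions requiring $n\ge3$ particles. He obtained the asymptotics $Ct^{-1/(n-1)}$ for $d\ge2n+4$ under a monotonicity assumption. Rate equations with a corrected constant such as $\kappa$ also arise in kinetic limits \cite{HR}.

We know of no earlier proof of the decay exponent, in any dimension, for the system considered here. One obstacle is the lack of monotonicity. In $A+B\to\emptyset$, an added particle changes the later configuration by a single particle. In $A+B+C\to\emptyset$, it can remove a $B$ and a $C$, each of which then spares two other particles, and so on.

\subsection{Main ideas behind the proofs}

\begin{itemize}
\item[(i)] \textbf{Boxes that contain a team are rare.} The imbalance between types in a box is the sum of an initial fluctuation and a martingale of square-root size. Hence a crowded box contains a team. Each such box causes a definite expected loss of particles, and the total loss cannot exceed the supply. (Bounding a number of events by the total drift of a supermartingale is also the device used for the oil and water model in \cite{CGHL}.) Fewer particles make the martingale smaller, so the argument can be iterated. This bounds all moments of the local density by $t^{-\alpha+o(1)}$.
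\item[(ii)] \textbf{One scalar field describes all types.} When $d(K-1)\ge4$, the local densities are close to $v+g_i$, where $g_i$ is the heat flow of the initial fluctuation. The field $v$ solves $\partial_tv=\Delta v-F(v+g)$ up to a polynomially small relative error. Unlike the particle system, this equation has a comparison principle.
\item[(iii)] \textbf{The field $v$ forgets its past.} We show this with explicit subsolutions and supersolutions. At the critical dimension we perturb a solution by a small multiple of the mean local density, a variant of a device from the theory of boundary blow-up \cite{MV}.
\end{itemize}

\subsection{Outline}

Section \ref{s.def} constructs the process and collects the basic identities. Section \ref{s.apriori} proves the moment bound, and Section \ref{s.low} deduces case (i) of both theorems. The equation for $v$ is derived in Section \ref{s.rate}, and is used for cases (ii) and (iii) in Sections \ref{s.high} and \ref{s.crit}. Section \ref{s.open} lists open questions. Two routine proofs are left to the Appendix.

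\section{Rigorous definition of the model}\label{s.def}

\subsection{Walks and clocks}

Give each particle an independent walk, defined for all time, and give each team an independent clock. A team is \emph{together} when all its members are at one site. If $\lambda<\infty$, its clock rings at rate $\lambda$ while it is together. If $\lambda=\infty$, the clock rings whenever the team comes together, including at time $0$, and simultaneous rings are ordered by independent uniform marks. If all members are alive at a ring, they die, and we call the ring a \emph{reaction}. Walks and clocks keep running after death.

These rules determine the process. In a time interval of length $\eps$, the paths that contain a jump form a Poisson process. The expected total number of sites visited by those of them that touch a given site is $O(\eps)$. For small $\eps$, comparison with a branching process shows that these paths link the sites into finite clusters, in each of which the rings can be processed in order. The system of all walks is stationary, so this step can be repeated. The process is a translation equivariant function of i.i.d.\ data, and is therefore ergodic.

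Write $\eta=\sum_i\eta_i$, and let $\F_t$ be the history up to time $t$. Let $R$ be the point process of reactions in $\Z^d\times[0,\infty)$, and let $R(\phi)$ be the sum of $\phi$ over its points.

\subsection{The balance identity}

Let $\Delta f(x)=\sum_{z\sim x}(f(z)-f(x))$ and $P_tf=p_t*f$. We use the local central limit theorem and the standard bounds, for $t\ge1$,
\begin{equation}\label{heat}
p_t(x)\le Ct^{-d/2}e^{-|x|/\sqrt t},\qquad \|p_t(\cdot+z)-p_t\|_1\le C|z|/\sqrt t,\qquad \|p_{t+s}-p_t\|_1\le Cs/t.
\end{equation}
A reaction lowers every $a_i$ by one. Hence for $\phi\in\ell^1(\Z^d)$ and $r\le s$,
\begin{equation}\label{balance}
\langle\phi,a_i(s)\rangle=\langle P_{s-r}\phi,a_i(r)\rangle-\int_{(r,s]}\langle P_{s-u}\phi,R(du)\rangle+\M_i(s)-\M_i(r).
\end{equation}
Here $\M_i=\M_i^{\phi,s}$ is the martingale on $[0,s]$ obtained by compensating the sum of $k_i^{-1}(P_{s-u}\phi(z)-P_{s-u}\phi(x))$ over the jumps $x\to z$, at times $u$, of living particles of type $i$. We allow $r=0-$, which refers to the initial configuration before any reaction.

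Put $g_i(\cdot,t)=P_t(a_i(\cdot,0-)-\rho_0)$. By Rosenthal's inequality,
\begin{equation}\label{gbound}
\|g_i(x,t)\|_p\le C_pt^{-d/4}\qquad(t\ge1).
\end{equation}

\begin{lemma}\label{coupling}
Along any sequence $t\to\infty$, copies of the process can be coupled with the white noises so that $t^{d/4}g_i(\lfloor\sqrt t\,x\rfloor,tu)\to\G_i(x,u)$ in $L^1$ for all $i$, $x\in\R^d$ and $u>0$.
\end{lemma}

The proof is in the Appendix. By \eqref{balance}, the conditional mean of $(a_1-a_2)(0,t)$ given the initial configuration is $(g_1-g_2)(0,t)$. So for large $t$,
\begin{equation}\label{weaklower}
\rho(t)\ge\tfrac12\E|(g_1-g_2)(0,t)|\ge ct^{-d/4}.
\end{equation}

In each of the three cases we will find probability kernels $\pi_t$ of width $o(\sqrt t)$ such that, under the coupling,
\begin{equation}\label{goal}
t^\alpha(\pi_t*a_i(t))(\lfloor\sqrt t\,x\rfloor)\to\varrho_i(x)\quad\text{in }L^1,\text{ for every }x.
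\end{equation}
Taking expectations gives Theorem \ref{main}. Theorem \ref{profile} follows by integrating against $f\in C_c(\R^d)$, because convolution with $\pi_t$ changes $f(\cdot/\sqrt t)$ by $o(t^{d/2})$ in $\ell^1$.

\subsection{First rings}

Suppose that the members of a team are at $x_1,\dots,x_K$ at time $\sigma$. Given $\F_\sigma$, its rings at points $(z,u)$ with $u>\sigma$ have intensity at most
\begin{equation}\label{intensity}
C\prod_{l=1}^Kp_{u-\sigma+1}(z-x_l).
\end{equation}
Indeed, a ring requires all members to be at $z$, or, if $\lambda=\infty$, one member to jump to $z$ while the others are there. It remains to note that $p_u(x')\le Cp_{u+1}(x)$ when $|x-x'|\le1$.

For $\phi\ge0$ on $\Z^d\times(\sigma,\infty)$, define
\[ \phi^\sharp(x,s)=\lambda^{-1}\phi(x,s)+\int_0^\infty\sum_z\phi(x+z,s+u)\,p_u(z)^K\,du. \]

\begin{lemma}\label{firstring}
If the team is alive at time $\sigma$, and $(X,T)$ is its first ring after $\sigma$, then
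\[ \E[\phi^\sharp(X,T)\one_{T<\infty}\mid\F_\sigma]=\int_\sigma^\infty\sum_z\phi(z,u)\prod_lp_{u-\sigma}(z-x_l)\,du. \]
\end{lemma}

\begin{proof}
The right side is the expected integral of $\phi$ along the path of the team, over the times when it is together. Split this integral at $T$. The part before $T$ has mean $\lambda^{-1}\E[\phi(X,T)\one_{T<\infty}\mid\F_\sigma]$, since the clock then rings at rate $\lambda$; this part is zero if $\lambda=\infty$. By the strong Markov property, the part after $T$ gives the second term of $\phi^\sharp$.
\end{proof}

Let $R^\sigma$ be the point process of first rings after $\sigma$ of all teams alive at $\sigma$. Then $R\le R^\sigma$ after time $\sigma$. Let $Q^\sigma(z,u)$ be the sum of $\prod_lp_{u-\sigma}(z-x_l)$ over these teams. By Lemma \ref{firstring},
\begin{equation}\label{renewal}
\E[R^\sigma(\phi^\sharp)\mid\F_\sigma]=\int_\sigma^\infty\sum_z\phi(z,u)Q^\sigma(z,u)\,du.
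\end{equation}
Expanding the product below and isolating the terms with a repeated particle gives
\begin{equation}\label{Q}
0\le\chi\prod_i\big(P_{u-\sigma}a_i(\sigma)(z)\big)^{k_i}-Q^\sigma(z,u)\le C\|p_{u-\sigma}\|_\infty\big(P_{u-\sigma}\eta(\sigma)(z)\big)^{K-1}.
\end{equation}

\subsection{Conventions and moment bounds}

Constants $c,C$ may depend on the parameters of the model and may differ between occurrences. We use a moment version of the stochastic domination notation of \cite{EKY}. We write $X\prec f$, or $X=O_\prec(f)$, if for all $p\ge1$ and $\eps>0$ we have $\|X\|_p\le C_{p,\eps}t^\eps f$ for large $t$, uniformly in all other parameters. This relation is preserved by products, weighted averages, conditional expectations, and maxima of polynomially many terms.

\begin{definition}
For $0\le\beta\le\alpha$, let $H(\beta)$ be the statement $P_t\eta(t)(0)\prec t^{-\beta}$.
\end{definition}

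Domination by the Poisson system of all walks gives $H(0)$. The next lemma is also proved in the Appendix. Norms of functions of space and time use Lebesgue measure in time.

\begin{lemma}\label{moments}
Assume $H(\beta)$, and let $s\in[t/2,3t]$. For deterministic $\phi$:
\begin{itemize}
\item[(a)] $\langle|\phi|,\eta(s)\rangle\prec t^{-\beta}\|\phi\|_1+\|\phi\|_\infty$;
\item[(b)] $R(|\phi|)\prec t^{-K\beta}\|\phi\|_1+\|\phi\|_\infty$, if $\phi$ vanishes up to time $t/2$;
\item[(c)] $\sup_{u\le s}|\M_i^{\phi,s}(u)|\prec t^{-\beta/2}\|\phi\|_2+\|\phi\|_\infty$.
\end{itemize}
\end{lemma}

\section{Preliminary bound on the density}\label{s.apriori}

This section gives the right exponent as an upper bound, up to a factor $t^\eps$.

\begin{prop}\label{apriori}
$H(\alpha)$ holds.
\end{prop}

Assume $H(\beta)$, and fix $\delta>0$ with
\begin{equation}\label{delta}
(K-1)\beta+(2K+1)\delta\le1.
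\end{equation}
Put $\ell=\lceil t^{(\beta+2\delta)/d}\rceil$. Then $\ell=o(\sqrt t)$, since $\beta+2\delta<1/2$. For a cube $B$ of side $\ell$, let $\bar a_i(B,s)$ and $\bar g_i(B,s)$ denote averages over $B$, and let $Z(B,s)=\min_i\bar a_i(B,s)$.

Apply \eqref{balance} with $r=0-$ and $\phi=\ell^{-d}\one_B$. The reaction term is the same for all $i$, and the martingales are $O_\prec(t^{-\beta-\delta})$. Thus for $s\in[t,2t]$,
\begin{equation}\label{cube}
\bar a_i(B,s)=Z(B,s)+\max_j(\bar g_i-\bar g_j)(B,s)+O_\prec(t^{-\beta-\delta}).
\end{equation}
Let $\Lambda$ be a cube of side between $\sqrt t$ and $2\sqrt t$, tiled by cubes $B$ of side $\ell$. Put $s_n=t+n\ell^2$ and $m=\lfloor t/\ell^2\rfloor$.

\begin{lemma}\label{rare}
The average of $Z(B,s_n)$ over the cubes $B$ of the tiling and over $0\le n<m$ is $O_\prec(t^{-\beta-\delta})$.
\end{lemma}

\begin{proof}
Call $(B,n)$ \emph{full} if $B$ contains a living team at time $s_n$, and choose one such team for each full pair. Apply Lemma \ref{firstring} to it, with $\phi$ the indicator of the time interval $(s_n,s_{n+1}]$. The right side is at least $c\ell^{2-d(K-1)}$ by the local central limit theorem. On the left, $\phi^\sharp$ vanishes after $s_{n+1}$, and $\phi^\sharp\le C\log t$ because $\sum_zp_u(z)^K\le C/(1+u)$. So, given $\F_{s_n}$, the team rings by time $s_{n+1}$ with probability at least
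\[ \theta=c\,\ell^{2-d(K-1)}/\log t. \]
If it rings, at least one of its members is dead at time $s_{n+1}$.

Let $Y_n$ count the particles that are alive and in $\Lambda$ at time $s_n$, and dead at time $s_{n+1}$. Then $\theta$ times the number of full pairs is at most $\sum_n\E[Y_n\mid\F_{s_n}]$. The dual Doob inequality \cite{Bu} states that
\[ \Big\|\sum_n\E[Y_n\mid\F_{s_n}]\Big\|_p\le p\Big\|\sum_nY_n\Big\|_p. \]
A particle dies only once. Hence $\sum_nY_n$ is at most the number of particles alive at time $t$ whose walk visits $\Lambda$ during $[t,2t]$. Given $\F_t$, this number is a sum of independent indicators. Its conditional mean is $\langle\psi,\eta(t)\rangle$, where the hitting probability $\psi$ has $\|\psi\|_1\le Ct^{d/2}$. Lemma \ref{moments}(a) therefore gives $\sum_nY_n\prec t^{d/2-\beta}$.

The number of pairs $(B,n)$ is of order $t^{1+d/2}\ell^{-d-2}$. So the fraction of full pairs is $O_\prec(t^{-1-\beta}\ell^{dK})$, which is $O_\prec(t^{-\delta})$ by \eqref{delta}. By Lemma \ref{moments}(a), the maximum of $Z$ over all pairs is $O_\prec(t^{-\beta})$. A pair that is not full has $Z<\ell^{-d}\le t^{-\beta-2\delta}$. The lemma follows.
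\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Assume $H(\beta)$ with $\beta<\alpha$, and take $\delta=(\alpha-\beta)/4$. Then \eqref{delta} holds because $2K+1\le4(K-1)$. Also $\beta+\delta\le d/4$. By \eqref{gbound}, \eqref{cube} and Lemma \ref{rare}, the average of $\eta(x,s_n)$ over $x\in\Lambda$ and $n<m$ is $O_\prec(t^{-\beta-\delta})$. Summing over translates of $\Lambda$ with the first bound in \eqref{heat}, we get
\[ \frac1m\sum_{n<m}P_{4t-s_n}\eta(s_n)(0)\prec t^{-\beta-\delta}. \]
Now apply \eqref{balance} with $\phi=p_{2t}$, $s=2t$ and $r=s_n$, and drop the reaction term:
\[ P_{2t}\eta(2t)(0)\le P_{4t-s_n}\eta(s_n)(0)+2\sum_ik_i\sup_u|\M_i(u)|. \]
The last term is $O_\prec(t^{-d/4})$ by Lemma \ref{moments}(c). Averaging over $n$ gives $H(\beta+\delta)$. Starting from $H(0)$, we obtain $H(\beta)$ for every $\beta<\alpha$. This is $H(\alpha)$, by the definition of $\prec$.
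\end{proof}

From now on Lemma \ref{moments} is used with $\beta=\alpha$.

\section{Proof of the theorems (Low dimension)}\label{s.low}

Suppose $d(K-1)<4$. Then $\alpha=d/4<1/(K-1)$, so \eqref{delta} holds with $\beta=\alpha$ and some $\delta>0$. Let $\cc$ be the constant in Theorem \ref{main}(i). Since $\G_j(0,1)$ has variance $(\rho_0/k_j)(8\pi)^{-d/2}$, we have $\cc=\E\max_j(\G_i-\G_j)(0,1)>0$.

As $\ell=o(\sqrt t)$, \eqref{heat} shows that $\bar g_j(B,s)-g_j(x,s)$ is $o(t^{-\alpha})$ in $L^2$ for $x\in B$. Taking expectations in \eqref{cube} and using Lemma \ref{coupling}, we find that uniformly in $s\in[t,2t]$,
\begin{equation}\label{lowmean}
\rho(s)=\E Z(B,s)+(\cc+o(1))s^{-\alpha}.
\end{equation}
In particular $\liminf t^\alpha\rho(t)\ge\cc$.

By Lemma \ref{rare} and translation invariance, the average of $\E Z(B,s_n)$ over $n<m$ is $O(t^{-\alpha-2\delta/3})$. So some $n\le t^{-\delta/3}m$ has $\E Z(B,s_n)=O(t^{-\alpha-\delta/3})$. For this $n$ we have $s_n=(1+o(1))t$ and $\rho(s_n)=(\cc+o(1))t^{-\alpha}$. Since $\rho$ is nonincreasing and $t$ is arbitrary, $t^\alpha\rho(t)\to\cc$.

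Returning to \eqref{lowmean} with $s=t$, we get $\E Z(B,t)=o(t^{-\alpha})$. Now \eqref{cube} gives \eqref{goal}, with $\pi_t$ uniform on a cube of side $\ell$. \qed

\section{The rate equation}\label{s.rate}

In the rest of the proof $d(K-1)\ge4$. Thus $\alpha=1/(K-1)\le d/4$ and $K\alpha=1+\alpha$. Put
\[ \delta=\frac{\alpha}{10d},\qquad\gamma=\alpha\delta\le\frac\delta2,\qquad h_j=h_j(t)=t^{1-j\delta}\quad(1\le j\le4). \]
These choices ensure that
\begin{equation}\label{small}
h_4^{-d/2}\le t^{-\alpha-5\delta}.
\end{equation}
For large $t$ define
\[ v(x,t)=\rho_0-\int_1^2\!\int_{[0,\,t-\theta h_2]}P_{t-u}R(du)(x)\,d\theta,\qquad V_i=v+g_i. \]
We write $v+g$ for the vector $V=(V_1,\dots,V_N)$.

\subsection{Regularity of the local densities}

\begin{lemma}\label{regular}
For $s\in[t-3h_2,t]$, $u\in[h_4,4h_2]$ and $x,z\in\Z^d$,
\[ P_ua_i(s)(z)-V_i(x,t)\prec t^{-\alpha-\delta/2}\big(1+|z-x|/\sqrt{h_2}\big). \]
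In particular $V_i\prec t^{-\alpha}$, $(V_i)_-\prec t^{-\alpha-\gamma}$ and $\E v(0,t)=\rho(t)+o(t^{-\alpha})$.
\end{lemma}

\begin{proof}
Apply \eqref{balance} with $\phi=p_u(z-\cdot)$ and $r=t-h_1$. By Lemma \ref{moments} and \eqref{small}, the reaction term is $O_\prec(t^{-\alpha-\delta})$ and the martingale is $O_\prec(t^{-\alpha-2\delta})$. The remaining kernel $p_{u+s-r}(z-\cdot)$ differs from $p_{h_1}(x-\cdot)$ by at most $C(h_2/h_1+|z-x|/\sqrt{h_1})$ in $\ell^1$, and by at most $Ch_1^{-d/2}$ pointwise. By Lemma \ref{moments}(a), the claimed bound therefore holds with $V_i(x,t)$ replaced by $P_{h_1}a_i(t-h_1)(x)$.

On the other hand, \eqref{balance} with $r=0-$ gives
\[ V_i(x,t)=\int_1^2P_{\theta h_2}a_i(t-\theta h_2)(x)\,d\theta+O_\prec(t^{-\alpha-2\delta}). \]
The bound just proved applies to the integrand, and the first assertion follows. The others follow by taking $s=t$ and $z=x$.
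\end{proof}

\subsection{The equation $\partial_tv=\Delta v-F(v+g)$}

\begin{prop}\label{rate}
The field $v$ is absolutely continuous in time, and
\[ (\partial_t-\Delta)v=-F(v+g)+e,\qquad e\prec t^{-1-\alpha-\gamma}. \]
\end{prop}

\begin{proof}
In the definition of $v$, a reaction at time $u$ has a weight $\omega(u,t)$, namely the measure of $\{\theta\in[1,2]:u\le t-\theta h_2(t)\}$. The derivative $\partial_t\omega$ equals $(1+O(t^{-2\delta}))/h_2$ for $t-2h_2<u<t-h_2$, and vanishes outside the closure of this interval. So it suffices to show that
\begin{equation}\label{target}
\frac1{h_2}\int_{(t-2h_2,\,t-h_2]}P_{t-u}R(du)(x)=F(V(x,t))+O_\prec(t^{-1-\alpha-\gamma}).
\end{equation}
Cut the interval into $m=\lceil t^\delta\rceil$ pieces $(\sigma_n,\sigma_{n+1}]$ of length $b=h_2/m$, which is of order $h_3$. Let $\zeta_n$ be the contribution of the $n$th piece to the integral. Lemma \ref{moments}(b) and \eqref{small} give $\zeta_n\prec bt^{-1-\alpha}$.

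The variables $\zeta_n-\E[\zeta_n\mid\F_{\sigma_n-b}]$ are martingale differences along even $n$, and also along odd $n$. By Burkholder's inequality their sum is $O_\prec(\sqrt m\,bt^{-1-\alpha})$, which is $O_\prec(h_2t^{-1-\alpha-\delta/2})$. Thus \eqref{target} reduces to
\begin{equation}\label{piece}
\E[\zeta_n\mid\F_{\sigma_n-b}]=bF(V(x,t))+O_\prec(bt^{-1-\alpha-\gamma}).
\end{equation}
Write $\sigma=\sigma_n$, $\sigma'=\sigma-b$, $I=(\sigma,\sigma+b]$ and $\E'=\E[\,\cdot\mid\F_{\sigma'}]$. Put
\[ \phi(z,u)=p_{t-\sigma}(x-z)\one_I(u),\qquad\psi=\phi^\sharp\one_I. \]
We prove \eqref{piece} in three steps.

\medskip\noindent\textbf{Step 1: the constant.}
Since $d(K-1)\ge4$, we have $\sum_zp_u(z)^K\le C(1+u)^{-2}$ and $\sum_z|z|p_u(z)^K\le C(1+u)^{-3/2}$. With \eqref{heat}, this gives for $s\in I$
\[ \big\|\psi(\cdot,s)-(\lambda^{-1}+G)p_{t-s}(x-\cdot)\big\|_1\le C\Big(\frac1{\sqrt{h_2}}+\frac1{1+\sigma+b-s}+\frac b{h_2}\Big). \]
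The integral of the right side over $I$ is at most $Cbt^{-\delta}$. Both kernels are bounded by $Ch_2^{-d/2}$. So by Lemma \ref{moments}(b),
\begin{equation}\label{step1}
(\lambda^{-1}+G)\zeta_n=R(\psi)+O_\prec(bt^{-1-\alpha-\delta}).
\end{equation}

\noindent\textbf{Step 2: most first rings are reactions.}
Consider a point $(z,u)$ of $R^\sigma-R$ with $u\in I$. It is a ring of a team that shares $j$ members, $1\le j\le K-1$, with another team, which rang at some $(z',s)$ with $\sigma<s\le u$. All these particles were alive at time $\sigma'$. Put $A(z,s)=P_{s-\sigma'+1}\eta(\sigma')(z)$. Then $A\prec t^{-\alpha}$ for $s\in I$, because $s-\sigma'\ge b$. Given $\F_{\sigma'}$, the intensity of such points $(z,u)$ is at most
\[ C\sum_{j=1}^{K-1}\Big[A(z,u)^{2K-j}+A(z,u)^{K-j}\int_\sigma^u\sum_{z'}A(z',s)^Kp_{u-s+1}(z-z')^j\,ds\Big]. \]
The first term covers $s=u$, which occurs only if $\lambda=\infty$ and a shared member jumps onto all the other members of both teams. For the second term, use \eqref{intensity} for the earlier ring, and use it again from time $s$ for the later ring. The $K-j$ unshared members of the later team move independently of the earlier team, which gives the factor $A(z,u)^{K-j}$.

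The first term is $O_\prec(t^{-1-2\alpha})$. For $w\ge1$ we have $\sum_{z'}p_w(z')^j\le Cw^{-\alpha(j-1)}$, and $1-\alpha(j-1)=\alpha(K-j)>0$. So the second term is $O_\prec(t^{-1-\alpha}(b/t)^{\alpha(K-j)})$. Since $\|\psi\|_1\le Cb$, we conclude that
\begin{equation}\label{step2}
\E'(R^\sigma-R)(\psi)\prec bt^{-1-\alpha-\gamma}.
\end{equation}

\noindent\textbf{Step 3: counting teams.}
After time $\sigma$ we have $\psi=\phi^\sharp$. So \eqref{renewal} gives
\[ \E'R^\sigma(\psi)=\int_I\sum_z\phi(z,u)\,\E'Q^\sigma(z,u)\,du. \]
For all $u\in I$ we have $\E'Q^\sigma(z,u)\le(P_{u-\sigma'}\eta(\sigma')(z))^K\prec t^{-1-\alpha}$. The times $u\le\sigma+h_4$ therefore contribute $O_\prec(bt^{-1-\alpha-\delta})$. For later times, \eqref{Q}, \eqref{small} and two applications of Lemma \ref{regular} give
\[ Q^\sigma(z,u)=\chi\prod_i\big(P_{h_2}a_i(\sigma')(x)\big)^{k_i}+O_\prec\Big(t^{-1-\alpha-\delta/2}\big(1+|z-x|/\sqrt{h_2}\big)\Big). \]
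The main term is $\F_{\sigma'}$-measurable. By Lemma \ref{regular} it equals $(\chi/\kappa)F(V(x,t))+O_\prec(t^{-1-\alpha-\delta/2})$. Hence
\[ \E'R^\sigma(\psi)=b(\lambda^{-1}+G)F(V(x,t))+O_\prec(bt^{-1-\alpha-\gamma}). \]
Together with \eqref{step1} and \eqref{step2}, this proves \eqref{piece}.
\end{proof}

\subsection{Comparison}

\begin{lemma}\label{compare}
Let $w_1,w_2,e_1,e_2$ be jointly translation invariant random fields on $\Z^d\times[s,t]$, with $w_1,w_2$ absolutely continuous in time. Assume that these fields and $\partial_uw_1,\partial_uw_2$ have moments of all orders, bounded on $[s,t]$. Suppose that
\[ (\partial_u-\Delta)w_1\le-f(w_1)+e_1,\qquad(\partial_u-\Delta)w_2\ge-f(w_2)-e_2, \]
where $f$ is nondecreasing, and may be random and depend on space and time. Then
\[ \|(w_1-w_2)_+(0,t)\|_p\le\|(w_1-w_2)_+(0,s)\|_p+\int_s^t\big(\|e_1(0,u)\|_p+\|e_2(0,u)\|_p\big)\,du. \]
\end{lemma}

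\begin{proof}
Let $w=w_1-w_2$. Since $\Delta(w_+)\ge\one_{w>0}\Delta w$, we have $(\partial_u-\Delta)w_+\le|e_1|+|e_2|$ for almost every $u$. Integrate against $p_{t-u}$, which the moment assumption permits, and apply Minkowski's inequality.
\end{proof}

The flow of the equation $z'=-\kappa z^K$ on $[0,\infty]$ will be denoted by
\[ \Phi_u(z)=\big(z^{1-K}+(K-1)\kappa u\big)^{-\alpha},\qquad y(u)=\Phi_u(\infty). \]
Note that $\kappa y(u)^{K-1}=\alpha/u$. To compare with $y(u-s)$ from time $s$, we compare with $\Phi_{u-s}(L)$ and let $L\to\infty$. The initial term in Lemma \ref{compare} then disappears.

\section{Proof of the theorems (High dimension)}\label{s.high}

Suppose $d(K-1)>4$. Decrease $\gamma$ if necessary so that $\alpha+\gamma\le d/4$. Then $g_i\prec t^{-\alpha-\gamma}$, and Proposition \ref{rate} and Lemma \ref{regular} become
\begin{equation}\label{scalar}
(\partial_t-\Delta)v=-\kappa v_+^K+O_\prec(t^{-1-\alpha-\gamma}),\qquad v\prec t^{-\alpha},\qquad v_-\prec t^{-\alpha-\gamma}.
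\end{equation}
We show that $t^\alpha v(0,t)\to y(1)$ in $L^1$. By Lemma \ref{regular}, this gives \eqref{goal} with $\pi_t=p_{h_4}$.

\subsection{Upper bound}

Take $s=t^{1-\gamma/2}$ and compare $v$ with $y(\cdot-s)$ on $[s,t]$. The accumulated error is $O_\prec(s^{-\alpha-\gamma})$. Both $s^{-\alpha-\gamma}$ and $y(t-s)-y(t)$ are $O(t^{-\alpha-\gamma/2})$. Hence
\begin{equation}\label{upper}
(v(0,t)-y(t))_+\prec t^{-\alpha-\gamma/2}.
\end{equation}

\subsection{Lower bound}

The zero function also satisfies \eqref{scalar}. To exclude it we need an estimate whose error is proportional to the density.

\begin{lemma}\label{positive}
$\liminf_{t\to\infty}t^\alpha\rho(t)>0$.
\end{lemma}

\begin{proof}
Let $t_{n+1}=t_n+h_2(t_n)$ with $t_0$ large. Fix $n\ge1$, and write $t=t_{n-1}$ and $I=(t_n,t_{n+1}+\sqrt t\,]$. For $u\in I$ we have $u-t\in[h_2,4h_2]$. By Lemma \ref{regular}, \eqref{upper} and Markov's inequality,
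\[ P_{u-t}a_i(t)(0)\le(1+t^{-\gamma/3})y(t)\quad\text{for all }i, \]
outside an event whose probability is smaller than any power of $t$. Use this for $K-1$ of the factors in \eqref{Q}. The remaining factor has mean $\rho(t)$, and the exceptional event is negligible by \eqref{weaklower}. Thus
\[ \E Q^t(0,u)\le\chi(1+Ct^{-\gamma/3})y(t)^{K-1}\rho(t). \]
Apply \eqref{renewal} with $\sigma=t$ and $\phi$ the indicator of $\{0\}\times I$. For $s\in(t_n,t_{n+1}]$ we have $\sum_x\phi^\sharp(x,s)\ge\lambda^{-1}+G-Ct^{-1/2}$. The expected number of reactions per site in this interval is $\rho(t_n)-\rho(t_{n+1})$. Since $R\le R^t$, we obtain
\begin{equation}\label{delay}
\rho(t_n)-\rho(t_{n+1})\le\eps_n\rho(t_{n-1}),\qquad\eps_n=\alpha\big(1+Ct_n^{-\gamma/3}\big)\frac{t_{n+1}-t_n}{t_n}.
\end{equation}

The times $t_n$ grow polynomially in $n$. So by \eqref{weaklower} there are arbitrarily large $n$ with $\rho(t_{n-1})\le2\rho(t_n)$. Start from such an $n$ beyond which all $\eps_n\le1/4$. Induction with \eqref{delay} gives $\rho(t_{n+1})\ge(1-2\eps_n)\rho(t_n)$ from then on. Substituting this into \eqref{delay} gives
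\[ \rho(t_{n+1})\ge\Big(1-\frac{\eps_n}{1-2\eps_{n-1}}\Big)\rho(t_n). \]
Consequently $\log(t_n^\alpha\rho(t_n))$ decreases in the $n$th step by at most $Ct_n^{-1-\gamma/3}(t_{n+1}-t_n)$. These amounts are summable, and $\rho$ is monotone, so the lemma follows.
\end{proof}

By Lemmas \ref{positive} and \ref{regular}, there is $c_0>0$ with $s^\alpha\E v(0,s)\ge c_0$ for all large $s$. By \eqref{scalar} and \eqref{upper}, we have $\kappa v_+^K\le(\alpha/t)v+O_\prec(t^{-1-\alpha-\gamma/2})$. Hence $t^\alpha v$ is a supersolution of the heat equation up to an error $O_\prec(t^{-1-\gamma/2})$. Lemma \ref{compare} with $f=0$ gives
\[ \E\big(s^\alpha P_{t-s}v(s)(0)-t^\alpha v(0,t)\big)_+\le Cs^{-\gamma/3}\qquad(t\ge s). \]
For fixed $s$, ergodicity and the spectral theorem give $P_{t-s}v(s)(0)\to\E v(0,s)$ in $L^2$. Letting $t\to\infty$ and then $s\to\infty$, we find that
\[ \E(c_0-t^\alpha v(0,t))_+\to0. \]

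Finally fix $M>1$, put $s=t/M$, and compare $v$ with $\Phi_{u-s}(c_0s^{-\alpha})$ on $[s,t]$. This gives
\[ \E\Big(\big(c_0^{1-K}/M+(K-1)\kappa(1-1/M)\big)^{-\alpha}-t^\alpha v(0,t)\Big)_+\to0. \]
The constant on the left tends to $y(1)$ as $M\to\infty$. With \eqref{upper}, this proves case (ii). \qed

\section{Proof of the theorems (Critical dimension)}\label{s.crit}

Suppose $d(K-1)=4$. Now $\alpha=d/4$, so $g_i$ has the same order as $v$.

\subsection{Exact solutions}

For $s\ge1$, let $v^s$ solve the lattice version of \eqref{limit}:
\[ (\partial_u-\Delta)v^s=-F(v^s+g),\qquad v^s(\cdot,s)=-\min_ig_i(\cdot,s). \]
To construct it, replace $F$ by the bounded Lipschitz function $F_L(V)=\kappa\prod_i\min\{(V_i)_+,L\}^{k_i}$ and use Picard iteration. Each $-g_i$ is a solution, since $F_L$ vanishes when a coordinate is zero. By comparison, the truncated solutions satisfy
\begin{equation}\label{squeeze}
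-\min_ig_i(\cdot,u)\le v^s(\cdot,u)\le P_{u-s}\big(-\min_ig_i(\cdot,s)\big).
\end{equation}
They decrease in $L$, and their limit is $v^s$. The same construction on $\R^d$, with mild solutions, defines $U^s$. The lower bound in \eqref{squeeze} and comparison show that $U^s$ increases as $s$ decreases.

\begin{lemma}\label{exact}
\begin{itemize}
\item[(i)] $\|v^s(0,u)\|_p\le C_pu^{-\alpha}$ for $1\le s\le u$.
\item[(ii)] For fixed $M>1$ and $x\in\R^d$, under the coupling, $t^\alpha v^{t/M}(\lfloor\sqrt t\,x\rfloor,t)\to U^{1/M}(x,1)$ in $L^1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The negative part, and the case $u\le2s$, are controlled by \eqref{squeeze} and \eqref{gbound}. For $u>2s$, put $g^*=\max_i|g_i|$ and note that
\[ F(w+g)\ge\kappa(w-g^*)_+^K\ge\kappa2^{-K}w_+^K-\kappa(g^*)^K. \]
Apply Lemma \ref{compare} on $[u/2,u]$, with $f(w)=\kappa2^{-K}w_+^K$ and $w_2$ a constant multiple of $y(\cdot-u/2)$. The error term has $L^p$ norm at most $C_pu^{-1-\alpha}$, which gives (i).

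(ii) The function $F$ is homogeneous of degree $K$, and $K\alpha=1+\alpha$. So $t^\alpha v^{t/M}(\lfloor\sqrt t\,x\rfloor,tu)$ solves a rescaled lattice equation with the same $F$, in which $g$ is rescaled as in Lemma \ref{coupling}. We have $0\le F-F_L\le C|V|^{K+1}/L$. By (i) and Lemma \ref{compare}, replacing $F$ by $F_L$ in the rescaled equation changes its solution by at most $C_M/L$ in $L^1$, uniformly in $t$. It therefore suffices to treat $F_L$.

Let $D(x,u)$ be the upper limit, as $t\to\infty$, of the $L^1$ distance between the truncated lattice and continuum solutions. It is bounded on $\R^d\times[1/M,1]$. Duhamel's formula, the local central limit theorem, Lemma \ref{coupling} and Fatou's lemma give
\[ D(x,u)\le C_L\int_{1/M}^u\big(e^{(u-r)\Delta}D(\cdot,r)\big)(x)\,dr. \]
Iterating this inequality shows that $D=0$.
\end{proof}

By Lemma \ref{exact}, $\E|U^s(x,1)|$ is bounded uniformly in $s$. Hence $U^s(x,1)$ increases to $U(x,1)$ in $L^1$. The same holds at other times by scaling. Moreover $\E U(0,1)\ge\E(-\min_i\G_i(0,1))>0$.

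\subsection{Loss of memory}

\begin{lemma}\label{forget}
$\displaystyle\lim_{M\to\infty}\limsup_{t\to\infty}t^\alpha\,\E|v(0,t)-v^{t/M}(0,t)|=0$.
\end{lemma}

\begin{proof}
Put $s=t/M$. At time $s$ we have $(v^s-v)_+=\max_i(V_i)_-\prec s^{-\alpha-\gamma}$. So Proposition \ref{rate} and Lemma \ref{compare} give $\E(v^s-v)_+(0,t)=o(t^{-\alpha})$ for fixed $M$.

For the other direction, fix $J>1$, assume $M>2J$, and put $r=t/J$. Write $o_*$ for any quantity whose product with $t^\alpha$ tends to zero when $t\to\infty$ and then $M\to\infty$, with $J$ fixed. Let $V^s=v^s+g$, which has nonnegative coordinates, and consider its weighted means
\[ S=\frac1K\sum_ik_iV_i^s,\qquad\Gamma=\prod_i(V_i^s)^{k_i/K}\le S. \]
Then $(\partial_u-\Delta)S=-F(V^s)=-\kappa\Gamma^K$. The geometric mean is superadditive, so for $w\ge0$,
\begin{equation}\label{super}
F(V^s+w)\ge\kappa(\Gamma+w)^K\ge\kappa\big(\Gamma^K+\Gamma^{K-1}w+w^K\big).
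\end{equation}

\noindent\textbf{Step 1: the difference is at most $y$.}
By \eqref{super}, $v^s+\Phi_{u-s}(L)$ is a supersolution for every $L$. Lemma \ref{compare} gives $\E(v-v^s-y(r-s))_+(0,r)=o(t^{-\alpha})$. Since $y(r-s)-y(r)=o_*$, we have
\begin{equation}\label{atmost}
\E(v-v^s-y(r))_+(0,r)=o_*.
\end{equation}

\noindent\textbf{Step 2: the mean $S$ is at least $y$.}
The field $S$ is a supersolution of $\partial_uw=\Delta w-\kappa w_+^K$. By Jensen's inequality, $P_{u-s}\Phi_{u-s}(S(\cdot,s))$ is a subsolution, and it has the same initial value. Using also $\Phi_{u-s}\ge\Phi_u$, we get
\[ \E(y(u)-S(0,u))_+\le y(u)\,\E\Big[1-\big(1+(y(u)/S(0,s))^{K-1}\big)^{-\alpha}\Big]. \]
By Lemma \ref{coupling}, $s^\alpha S(0,s)$ converges in law to $K^{-1}\sum_ik_i\G_i(0,1)-\min_i\G_i(0,1)$. This is almost surely positive because $N\ge2$. For $u\ge r$ we have $s^\alpha y(u)\le C(J/M)^\alpha$. Hence
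\begin{equation}\label{atleast}
\sup_{r\le u\le t}\E(y(u)-S(0,u))_+=o_*.
\end{equation}

\noindent\textbf{Step 3: a decaying supersolution.}
On $[r,t]$ put
\[ \eps(u)=(1+\log(u/r))^{-\alpha},\qquad w=v^s+\eps S. \]
Then $\eps(r)=1$ and $\eps'=-\alpha\eps^K/u=-\kappa y^{K-1}\eps^K$. By \eqref{super} and $S\ge\Gamma$, we have $F(V^s+\eps S)\ge(1+\eps)F(V^s)+\kappa(\eps S)^K$. Therefore
\begin{align*}
(\partial_u-\Delta)w+F(w+g)&=-(1+\eps)F(V^s)+\eps'S+F(V^s+\eps S)\\
&\ge\kappa\eps^KS\,(S^{K-1}-y^{K-1})\ \ge\ -\frac{(y-S)_+}u.
\end{align*}
By \eqref{atmost} and \eqref{atleast}, $\E(v-w)_+(0,r)=o_*$. Lemma \ref{compare}, Proposition \ref{rate} and \eqref{atleast} now give $\E(v-w)_+(0,t)=o_*$. Since $\E S(0,t)\le Ct^{-\alpha}$ by Lemma \ref{exact}(i),
\[ \E(v-v^s)_+(0,t)\le C(1+\log J)^{-\alpha}t^{-\alpha}+o_*. \]
The constant $C$ does not depend on $J$, so letting $J\to\infty$ finishes the proof.
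\end{proof}

Lemmas \ref{exact} and \ref{forget} show that $t^\alpha v(\lfloor\sqrt t\,x\rfloor,t)\to U(x,1)$ in $L^1$. With Lemmas \ref{coupling} and \ref{regular}, this gives \eqref{goal} for $\pi_t=p_{h_4}$. This proves case (iii), and completes the proof of Theorems \ref{main} and \ref{profile}. \qed

\section{Open Questions}\label{s.open}

\subsection{Unequal jump rates}

Our proof uses the common jump rate, through the cancellation of the reaction term in \eqref{cube} and the reduction to a single field $v$. It does not cover types with different jump rates. Is the exponent still $\alpha$ for all positive rates?

\subsection{The critical constant}

The law of $U(0,1)$ depends on both $\rho_0$ and $\kappa$. Can its mean be computed explicitly, for instance for $A+B+C\to\emptyset$ in the plane?

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{coupling}}

The variables $g_i(x,t)$ are weighted sums of independent centered Poisson variables. The Lindeberg theorem and the local central limit theorem give convergence of the finite-dimensional distributions of the rescaled fields. By Skorokhod's theorem we may assume almost sure convergence on a countable dense set of points $(x,u)$. By \eqref{gbound} this convergence also holds in $L^1$. For $u,u'$ in a compact subset of $(0,\infty)$, \eqref{heat} gives
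\[ \|g_i(z,tu)-g_i(z',tu')\|_2\le Ct^{-d/4}\big(|z-z'|/\sqrt t+|u-u'|\big)^{1/2}. \]
The limit is continuous in $L^2$, so the convergence extends to all points. \qed

\subsection{Proof of Lemma \ref{moments}}

Suppose that the $m$th factorial moment measure of a point process has density at most $C_{m,\eps}t^\eps\theta^m$, for all $m$ and $\eps$. Expanding the $p$th power of the sum of $|\phi|$ over its points, we see that the $p$th moment is at most
\[ C_{p,\eps}t^\eps\sum_{m=1}^p(\theta\|\phi\|_1)^m\|\phi\|_\infty^{p-m}. \]
So the sum is $O_\prec(\theta\|\phi\|_1+\|\phi\|_\infty)$.

(a) Ignore the deaths after time $t/4$. The $m$th factorial moment density of the living particles at time $t/2$ is then at most $\E\prod_{l\le m}P_{t/4}\eta(t/4)(x_l)$. By $H(\beta)$ and H\"older's inequality, this is at most $C_{m,\eps}t^{\eps-m\beta}$. The bound persists at later times because $p_u$ is doubly stochastic. So we may take $\theta=t^{-\beta}$.

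(b) Distinct reactions after time $t/2$ are rings of disjoint teams that were alive at time $t/2$. Given $\F_{t/2}$, disjoint teams ring independently. Combine the bound from (a) for $mK$ particles with \eqref{intensity}, whose sum over $x_1,\dots,x_K$ is a constant. This shows that we may take $\theta=t^{-K\beta}$.

(c) The jumps of $\M_i$ are at most $2\|\phi\|_\infty$. Its predictable variation is at most $\int_0^s\langle\psi_u,\eta(u)\rangle\,du$, where
\[ \psi_u(x)=\sum_{z\sim x}\big(P_{s-u}\phi(z)-P_{s-u}\phi(x)\big)^2. \]
By \eqref{heat} and Young's inequality,
\[ \|\psi_u\|_1\le\frac{C\|\phi\|_2^2}{1+s-u},\qquad\|\psi_u\|_\infty\le\frac{C\|\phi\|_\infty^2}{1+s-u}. \]
Apply (a) at time $u$, or Poisson domination when $u$ is bounded. The predictable variation is then
\[ O_\prec\Big(\int_0^s\frac{(1+u)^{-\beta}\|\phi\|_2^2+\|\phi\|_\infty^2}{1+s-u}\,du\Big)=O_\prec\big(t^{-\beta}\|\phi\|_2^2+\|\phi\|_\infty^2\big). \]
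For $p\ge2$, the Burkholder--Rosenthal inequality (see \cite{Bu}) bounds $\|\sup|\M_i|\|_p$ by $C_p(\|\langle\M_i\rangle_s\|_{p/2}^{1/2}+\|\phi\|_\infty)$. This gives (c). \qed

\begin{thebibliography}{99}
\bibitem{BK} J. van den Berg and H. Kesten. Asymptotic density in a coalescing random walk model. \emph{Ann. Probab.} 28 (2000), 303--352.
\bibitem{BP} A. Bou-Rabee and C. Panagiotis. Sharpness and critical scaling of parking. arXiv:2609.02820 (2026).
\bibitem{BL91} M. Bramson and J. L. Lebowitz. Asymptotic behavior of densities for two-particle annihilating random walks. \emph{J. Stat. Phys.} 62 (1991), 297--372.
\bibitem{BL01} M. Bramson and J. L. Lebowitz. Spatial structure in low dimensions for diffusion limited two-particle reactions. \emph{Ann. Appl. Probab.} 11 (2001), 121--181.
\bibitem{Bu} D. L. Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.} 1 (1973), 19--42.
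\bibitem{CRS} M. Cabezas, L. T. Rolla and V. Sidoravicius. Recurrence and density decay for diffusion-limited annihilating systems. \emph{Probab. Theory Related Fields} 170 (2018).
\bibitem{CGHL} E. Candellero, S. Ganguly, C. Hoffman and L. Levine. Oil and water: a two-type internal aggregation model. \emph{Ann. Probab.} 45 (2017).
\bibitem{EKY} L. Erd\H{o}s, A. Knowles and H.-T. Yau. Averaging fluctuations in resolvents of random band matrices. \emph{Ann. Henri Poincar\'e} 14 (2013).
\bibitem{HR} A. Hammond and F. Rezakhanlou. The kinetic limit of a system of coagulating Brownian particles. \emph{Arch. Ration. Mech. Anal.} 185 (2007).
\bibitem{JJLS} T. Johnson, M. Junge, H. Lyu and D. Sivakoff. Particle density in diffusion-limited annihilating systems. \emph{Ann. Probab.} 51 (2023).
\bibitem{KMOR} K. Kang, P. Meakin, J. H. Oh and S. Redner. Universal behaviour of $N$-body decay processes. \emph{J. Phys. A} 17 (1984), L665.
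\bibitem{KR} K. Kang and S. Redner. Fluctuation-dominated kinetics in diffusion-controlled reactions. \emph{Phys. Rev. A} 32 (1985), 435.
\bibitem{LC} B. P. Lee and J. Cardy. Renormalization group study of the $A+B\to\emptyset$ diffusion-limited reaction. \emph{J. Stat. Phys.} 80 (1995).
\bibitem{MV} M. Marcus and L. V\'eron. Uniqueness and asymptotic behavior of solutions with boundary blow-up for a class of nonlinear elliptic equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 14 (1997).
\bibitem{OZ} A. A. Ovchinnikov and Ya. B. Zeldovich. Role of density fluctuations in bimolecular reaction kinetics. \emph{Chem. Phys.} 28 (1978).
\bibitem{St} D. Stephenson. Asymptotic density in a threshold coalescing and annihilating random walk. \emph{Ann. Probab.} 29 (2001), 137--175.
\bibitem{TW} D. Toussaint and F. Wilczek. Particle--antiparticle annihilation in diffusive motion. \emph{J. Chem. Phys.} 78 (1983).
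\end{thebibliography}

\end{document}
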